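\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prob}{Problem}
\newtheorem*{ProbA}{Problem A}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}

\begin{document}

\title[Polynomial integrals of stationary vacuum metrics]{Polynomial integrals of stationary vacuum metrics: a hidden symmetry forces an axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary, asymptotically flat vacuum metrics of non-zero mass, with no further symmetry assumed. We prove that if such a metric has a Killing tensor of any rank which is not generated by the metric and the stationary Killing field, then it is axisymmetric.

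We also find all Killing tensors of these metrics outside the Kerr family: they are polynomials in the metric and in one or two Killing fields. Thus one irreducible Killing tensor of arbitrary rank characterises Kerr among all stationary fields.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and statement of the problem}
A stationary metric on $\rr\times\Sigma^3$ can be written as
\[
g=-e^{2U}(dt-A)^2+e^{-2U}h ,
\]
where the function $U$, the 1-form $A$ and the Riemannian metric $h$ live on $\Sigma$. If $g$ is a vacuum metric, then Hansen's potential $\Phi=\Phi_M+i\Phi_J$ \cite{Ha} satisfies
\begin{equation}\label{vac}
\begin{gathered}
e^{-2U}=\sqrt{1+4\Phi\bar\Phi}-2\Phi_M,\qquad
dA=2*_h\big(e^{-2U}d\Phi_J-\Phi_J\,de^{-2U}\big),\\
\Ric(h)=2\,d\Phi\,d\bar\Phi-\tfrac12\big(d\sqrt{1+4\Phi\bar\Phi}\big)^2 .
\end{gathered}
\end{equation}

We call $g$ \emph{asymptotically flat of mass} $M\in\rr\setminus\{0\}$ if one can add a point $\Lambda$ to $\Sigma$ and choose a function $\Omega>0$ on $\Sigma$ such that $\Omega$, $\tilde h=\Omega^2h$ and $\tilde\Phi=\Omega^{-1/2}\Phi$ are real-analytic near $\Lambda$, and
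\[
\Omega=0,\quad d\Omega=0,\quad \tilde\nabla d\Omega=2\tilde h,\quad \tilde\Phi=-M\qquad\text{at }\Lambda .
\]
By theorems of Beig and Simon \cite{BS} and Kundu \cite{Ku}, this follows from the usual fall-off conditions when the mass is non-zero. All statements below concern a neighbourhood of infinity, so $\Sigma$ is a small punctured ball around $\Lambda$.

Let $H=\frac12g^{ij}p_ip_j$. A \emph{polynomial integral} is a function $K$ on the cotangent bundle which is polynomial in momenta and satisfies $\{H,K\}=0$. Its homogeneous parts are the Killing tensors of $g$. The functions $H$ and $E=-p_t$ are always integrals. If $g$ is axisymmetric, so is the axial angular momentum $\mathcal J$. The Kerr metric has in addition the quadratic integral of Carter \cite{Ca}.

\begin{ProbA}
Find all stationary, asymptotically flat vacuum metrics of non-zero mass which have a polynomial integral, of any degree, that is not a polynomial in $H$ and $E$.
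\end{ProbA}

The question comes from the theory of test particles orbiting compact bodies. Brink \cite{Br} proposed to look for a quartic analogue of Carter's integral for non-Kerr metrics, and the list of open problems \cite[\S3.1.2]{BMMT} asks for stationary axisymmetric Einstein metrics with Killing tensors of higher order.

The results known to us all assume axial symmetry. In addition they bound the degree, fix the metric, or are perturbative. For the Zipoy--Voorhees metric with $\delta=2$, Kruglikov and Matveev \cite{KM} excluded an additional integral of degree $\le6$, and Maciejewski, Przybylska and Stachowiak \cite{MPS} excluded meromorphic integrability. Vollmer treated degree $3$ for static axisymmetric metrics \cite{Vo1}, and degrees up to $7$, $9$ and $11$ for three particular metrics \cite{Vo2}. Quadratic integrals of static axisymmetric metrics are studied in \cite{MW,Kok}, and small deformations of the Schwarzschild metric in \cite{FH}.

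\subsection{Main result: every hidden symmetry comes with an axis}

\begin{thm}\label{main1}
Let $g$ be a stationary, asymptotically flat vacuum metric of non-zero mass. If $g$ has a polynomial integral which is not a polynomial in $H$ and $E$, then $g$ is axisymmetric.
\end{thm}

\begin{rem}[\textbf{What is not assumed}]
The degree is arbitrary. We do not assume that the integral commutes with $E$, or that the geodesic flow is integrable: a priori the integral is only the third of the four needed for Liouville integrability. Nothing is assumed about the source of the field or about a horizon.
\end{rem}

\subsection{Second main result: the list of all integrals}

\begin{thm}\label{main2}
Let $g$ be a stationary, asymptotically flat vacuum metric of non-zero mass. Then one of the following holds.
\begin{enumerate}
\item[(i)] $g$ is not axisymmetric, and its algebra of polynomial integrals is $\rr[H,E]$.
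\item[(ii)] $g$ is axisymmetric, and its algebra of polynomial integrals is $\rr[H,E,\mathcal J]$.
\item[(iii)] $g$ is a Kerr metric, with an arbitrary (possibly zero) rotation parameter.
\end{enumerate}
\end{thm}

Theorems \ref{main1} and \ref{main2} solve Problem A. In particular, the metrics asked for in \cite{BMMT} cannot be found among the non-Kerr metrics of our class.

\begin{rem}[\textbf{Local integrals}]
Killing tensors of a given rank are the parallel sections of a linear connection built from the metric, see e.g. \cite{KM2}. So they form a finite-dimensional space, and for an analytic metric they are analytic and extend along paths. Since $\rr\times\Sigma$ is simply connected, both theorems also apply to integrals defined over a connected open subset.
\end{rem}

\section{Time-independence of integrals and overview of the proof}

\subsection{Scheme of the proof}
The starting point is an idea of Matveev and Shevchishin \cite{MS}, who used it to classify superintegrable surfaces of revolution. The Poisson bracket with a linear integral is an endomorphism of the finite-dimensional space of integrals of a given degree. It is therefore enough to examine its eigenvectors and Jordan blocks, whose dependence on the cyclic coordinate is explicit. We apply this to $E$ in \S\ref{time}, to all rotations of the asymptotic Euclidean space in \S\ref{expansion}, and to $\mathcal J$ in \S\ref{modes}. In \cite{MS} the idea leads to an ordinary differential equation for the metric. Here it allows us to expand every integral near the complex null cone of $\Lambda$, and the remaining steps are as follows.
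\begin{itemize}
\item On this cone the metric is described by one series $F$, the generating function of its multipole moments. The leading term of an integral is a polynomial $f$. In Section \ref{S3} we derive four \emph{Principal equations} relating $f$ and $F$. Their form does not depend on the degree of the integral.
\item In Section \ref{S4} we describe a discrete series of \emph{special} solutions $F$. They are axisymmetric, and the first of them is Kerr.
\item In Section \ref{S5} we show that for non-special $F$ the polynomial $f$ determines a rotation preserving $F$. This proves Theorem \ref{main1}.
\item In Section \ref{S6} we exclude additional integrals for the non-Kerr special solutions and finish the proof of Theorem \ref{main2}.
\end{itemize}

Three further ingredients come from earlier work. Multipole moments were encoded on complex null geodesics through $\Lambda$ by B\"ackdahl and Herberthson \cite{BH}; see also \cite{Fr}. The coordinates of \S\ref{coord} are a complex version of the Bondi coordinates in dimension three \cite{ABS}. Studying a polynomial integral through its leading coefficient in an isotropic direction goes back to Birkhoff and Kolokoltsov \cite{Kol}.

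\subsection{Normalisation at infinity and multipole moments}
We use the formula
\begin{equation}\label{conf}
\Ric(\Omega^{-2}\tilde h)=\Ric(\tilde h)+\Omega^{-1}\tilde\nabla d\Omega+\big(\Omega^{-1}\tilde\Delta\Omega-2\Omega^{-2}|d\Omega|^2\big)\tilde h .
\end{equation}
First take $\Omega=\Phi\bar\Phi/M^2$, so that $d\operatorname{Re}\tilde\Phi=0$ at $\Lambda$. Along every $\tilde h$-geodesic $\gamma$ from $\Lambda$ solve $\varrho''=-\Ric(\tilde h)(\gamma',\gamma')\varrho$ with $\varrho(0)=1$, $\varrho'(0)=0$. This defines an analytic function $\varrho$, and we replace $\Omega$ by $\Omega/\varrho$. We still have $d\operatorname{Re}\tilde\Phi(\Lambda)=0$, and by \eqref{conf}
\begin{equation}\label{gauge}
\Ric(\tilde h)(\gamma',\gamma')=0\quad\text{on all complex null geodesics through }\Lambda .
\end{equation}
Let $\tilde x\in\rr^3$ be normal coordinates of $\tilde h$ at $\Lambda$, let $\Gamma=\tilde x\cdot\tilde x$, and let $\mathcal N=\{\Gamma=0\}\subset\cc^3$. Since the construction is canonical, symmetries of $(h,\Phi)$ act linearly on $\tilde x$.

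\begin{lem}\label{cone}
We have $\Omega=\Gamma/\omega$, where $\omega$ is analytic and equals $1$ on $\mathcal N$. Moreover, $\tilde h(v,v)=v\cdot v$ for all vectors $v$ tangent to $\mathcal N$.
\end{lem}

\begin{proof}
By \eqref{vac}, $\Ric(h)$ differs from $\tilde\Phi\bar{\tilde\Phi}\,d\Omega^2/(2\Omega)$ by an analytic tensor. So \eqref{conf} shows that on $\{\Omega=0\}$ we have $|d\Omega|^2=0$, and $\tilde\nabla d\Omega$ is a combination of $\tilde h$ and $d\Omega^2$. Hence the trajectories of $\tilde\nabla\Omega=2\tilde x+\dots$ in $\{\Omega=0\}$ run along null geodesics. They tend to $\Lambda$ in backward time, so these geodesics pass through $\Lambda$. Thus $\{\Omega=0\}\subset\mathcal N$, and $\omega=\Gamma/\Omega$ is analytic with $\omega(\Lambda)=1$.

Let $\ell$ be null and $\ell'\cdot\ell=0$. The field $j=s\ell'$ is a Jacobi field along $\gamma(s)=s\ell$, orthogonal to $\gamma'$. In dimension three, the Jacobi equation modulo $\gamma'$ is scalar, with coefficient $\Ric(\tilde h)(\gamma',\gamma')=0$. So $\tilde h(j,j)=j\cdot j$, which is the last assertion. It also gives $\tilde\nabla d\Gamma(j,j)=2\tilde h(j,j)$, while $\tilde\nabla d\Gamma(\gamma',\cdot)=2\tilde h(\gamma',\cdot)$ by the Gauss lemma. Comparing the components $(j,j)$ and $(\gamma',\cdot)$ of $\tilde\nabla d(\Gamma/\omega)$, we obtain $d\omega(\gamma')=0$.
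\end{proof}

The Geroch--Hansen multipole moments \cite{Ge,Ha} are the values at $\Lambda$ of the tensors $P_0=\tilde\Phi$ and $P_{l+1}$, where $P_{l+1}$ is the symmetric trace-free part of $\tilde\nabla P_l-\frac12l(2l-1)\Ric(\tilde h)\otimes P_{l-1}$. By \eqref{gauge}, for null $\ell$ we have, as in \cite{BH},
\[
\tilde\Phi(s\ell)=\sum_l P_l(\ell,\dots,\ell)\,s^l/l!\,.
\]
So the moments carry the same information as $\tilde\Phi|_{\mathcal N}$. We use two known facts.
\begin{itemize}
\item[(M1)] If a linear isometry of the tangent spaces at infinity identifies the moments of two solutions, then it is induced by an isometry near infinity identifying the pairs $(h,\Phi)$ \cite{BS,Ku}. In particular, $g$ is axisymmetric if its moments are.
\item[(M2)] The Kerr metric with rotation vector $\mathbf a\in\rr^3$ has $\tilde\Phi(s\ell)=-M(1-2is\,\mathbf a\cdot\ell)^{-1/2}$ \cite{Ha,BH}.
\end{itemize}

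\subsection{All polynomial integrals commute with $E$}\label{time}
Put $x=\tilde x/\Gamma=r\theta$ with $\theta\in S^2$, and $\sigma=1/r$. By the Gauss lemma, $h=\omega^2(dr^2+r^2h_\sigma)$, where $h_\sigma$ is a metric on $S^2$ analytic in $\sigma$, and $\omega=1+O(\sigma^2)$. Since $dA=O(r^{-3})$, we can redefine $t$ so that $A=-\int_r^\infty\iota_{\partial_r}dA\;dr$. Then
\[
H=\tfrac12(p_r^2-E^2)-M\sigma(p_r^2+E^2)+\sigma^2H',
\]
where $H'$ is analytic in $(\sigma,\theta,p_r,p_\theta,E)$ up to $\sigma=0$.

Let $Z$ be the Hamiltonian field of $H$ divided by $\sigma^2$, with the $t$-component omitted. It is analytic up to $\sigma=0$, where $Z\sigma=-p_r$. Near a point with $\sigma=0$, $p_r>0$ it is transversal to $\{\sigma=0\}$. By the flow-box theorem:
\begin{itemize}
\item[(R)] Near such a point, every analytic $t$-independent integral defined for $\sigma>0$ extends analytically across $\sigma=0$.
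\end{itemize}

\begin{prop}\label{stat}
Every polynomial integral is independent of $t$. As a polynomial in $(p_r,p_\theta,E)$, it has coefficients analytic in $(\sigma,\theta)$ up to $\sigma=0$.
\end{prop}

\begin{proof}
The second statement follows from the first and (R), by interpolation in the momenta.

Work near a point as in (R). Let $k$ be the integral of $Z$ which equals $p_r$ at $\sigma=0$, so that $k^2=E^2+2H$. Along a trajectory, $p_r^2=k^2+2M\sigma(k^2+E^2)+O(\sigma^2)$ and $dt/d\sigma=-\sigma^{-2}(E/p_r)(1+4M\sigma+O(\sigma^2))$. Hence $t-T$ is an integral for a function of the form
\[
T=\frac{E}{k\sigma}-b\log\sigma+(\text{analytic}),\qquad b=\frac{ME(3k^2-E^2)}{k^3}.
\]
The operator $\partial_t=\{\cdot,p_t\}$ acts on the space of complex integrals of degree $D$. If it is not zero, one of two cases occurs.

\smallskip\noindent\textbf{Case 1: there is an eigenvalue $\lambda\ne0$.}
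An eigenvector is $e^{\lambda t}K'$, with $K'$ independent of $t$. By (R), $K'=Qe^{-\lambda T}$, where $Q$ is analytic and not identically zero on $\{\sigma=0\}$. Then
\[
\partial_E^{D+1}K'=e^{-\lambda T}\Big(Q\,\big(\tfrac{-\lambda}{p_r\sigma}\big)^{D+1}+O(\sigma^{-D}|\log\sigma|)\Big)\ne0 ,
\]
although $K'$ has degree $D$.

\smallskip\noindent\textbf{Case 2: there is a Jordan block with eigenvalue $0$.}
Then some $tQ+K'$ is an integral, where $Q\ne0$ is a polynomial integral and $Q,K'$ are independent of $t$. By (R), $K'+TQ$ is analytic. So $K'$ is the sum of $Qb\log\sigma$ and a function with at most a simple pole at $\sigma=0$. Differentiating $D+1$ times in the momenta, we see that $B=Qb$ is polynomial in momenta. Thus
\[
B^2(E^2+2H)^3=\big(MQE(2E^2+6H)\big)^2 .
\]
On each cotangent space the quadratic form $E^2+2H$ has rank $\ge3$, so it is irreducible. It occurs to an odd power on the left and to an even power on the right, a contradiction.
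\end{proof}

\subsection{Expansion of an integral at infinity}\label{expansion}
Let $K$ be an integral of degree $D$. By Proposition \ref{stat} it is the sum of a series $\sum_{j\ge-D}K_{(j)}$, where the Cartesian coefficients of $K_{(j)}$ are homogeneous of degree $-j$ in $x$. Expand $H=\sum_{j\ge0}H_{(j)}$ in the same way.

\begin{lem}\label{finite}
The coefficients of $K_{(j)}$ have the form $\sigma^j\cdot$(polynomial in $\theta$ of degree $\le j+3D$). The first non-zero $K_{(j)}$ is a polynomial in $E$, $p$ and $L=x\times p$.
\end{lem}

\begin{proof}
Decompose functions into isotypic components under $SO(3)$. In normal coordinates, the Taylor term of order $j$ of $\tilde h$ is an equivariant polynomial in the tensors $\tilde\nabla^i\Ric(\Lambda)$, of total rank $j$. So it contains only spins $\le j$. The same holds for the scalars $\omega$ and $\tilde\Phi$. Since $H$ is built from these by equivariant operations, $H_{(j)}$ contains only spins $\le j$.

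We have $\{H_{(0)},K_{(j)}\}=-\sum_{i\ge1}\{H_{(i)},K_{(j-i)}\}$. The operator $\{H_{(0)},\cdot\}$ commutes with rotations. Its kernel in degree $\le D$ consists of polynomials in $E,p,L$ \cite{Th}, which have spins $\le D$. By induction, $K_{(j)}$ contains only spins $\le j+2D$, and the lemma follows.
\end{proof}

\section{Principal equations}\label{S3}

\subsection{Coordinates near the null cone}\label{coord}
Take a real orthonormal basis $e_0,e_1,e_2$, put $e_\pm=\frac12(e_1\pm ie_2)$, and let $\ell(z)=e_-+ze_0-z^2e_+$. This vector is null. Define complex coordinates by
\[
x=X\ell(z)+Ye_+,\qquad\text{that is,}\qquad\tilde x=\ell(z)/Y+e_+/X .
\]
Then $r^2=XY$ and $dx\cdot dx=dX\,dY+X^2dz^2$, and $\mathcal N$ is given by $X=\infty$.

Let $\mathcal R$ be the ring of formal series $\sum c_{bb'}(z)X^bY^{b'}$ with polynomial coefficients, where $b,b'\in\frac12\mathbb Z$ and both $b$ and the \emph{degree} $b+b'$ are bounded above. By Lemma \ref{finite}, the coefficients of every polynomial integral belong to $\mathcal R$. From now on all computations are formal, and $O(X^b)$ refers to powers of $X$. We call a series \emph{even} if it contains only integer powers of $X$, and \emph{odd} if it contains none.

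The potential $\Phi$ is odd, and $\Phi=X^{-1/2}F+O(X^{-3/2})$, where
\[
F(Y,z)=Y^{-1/2}\tilde\Phi(\ell(z)/Y)=u+i\psi .
\]
Here $u$ and $\psi$ come from $\Phi_M$ and $\Phi_J$. We put $\bar F=u-i\psi$ and $w=F\bar F=u^2+\psi^2$. By our normalisation,
\begin{equation}\label{decay}
u=-MY^{-1/2}+O(Y^{-5/2}),\quad\psi=O(Y^{-3/2}),\quad w=M^2Y^{-1}+O(Y^{-3}).
\end{equation}

\begin{lem}\label{bondi}
There is a formal change of coordinates, which is the identity at $X=\infty$ and in the highest degree, after which
\begin{gather*}
h=\beta\,dX\,dY+\Theta\,dY^2+X^2(dz-\Xi\,dY)^2,\\
\beta=1-\frac{w}{2X}+O(X^{-2}),\qquad\Theta=O(1),\qquad\Xi=O(X^{-2}),
\end{gather*}
with even $\beta,\Theta,\Xi$. In a suitable gauge,
\[
A_X=0,\qquad A_z=2i\psi X^{1/2}+O(1),\qquad A_Y=-2i\psi_zX^{-1/2}+O(X^{-1}).
\]
\end{lem}

\begin{proof}
Put $\rho=1/X$ and $\hat h=\rho^2h=\omega^2Y^2\tilde h$. By Lemma \ref{cone} and the Gauss lemma, at $\rho=0$ we have $\hat h_{YY}=\hat h_{Yz}=0$, $\hat h_{zz}=1$ and $\hat h_{\rho Y}=-\frac12$. Hence the equations $|dY'|^2=0$ and $\langle dY',dz'\rangle=0$ can be solved recursively in powers of $\rho$, with $Y'=Y+O(\rho)$ and $z'=z+O(\rho)$. Define $X'$ by $|dz'|_h=1/X'$. For the flat metric this changes nothing, so the corrections have lower degree.

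Dropping the primes, we get $\hat h=-\beta\,d\rho\,dY+\rho^2\Theta\,dY^2+(dz-\Xi\,dY)^2$ with
\[
\beta=1+\beta_1\rho+\dots,\qquad\rho^2\Theta=\Theta_1\rho+\dots,\qquad\Xi=\Xi_1\rho+\dots .
\]
At $\rho=0$ the Christoffel symbols give
\[
\hat\nabla d\rho=-\beta_1d\rho^2-2\Xi_1d\rho\,dz+2\Theta_1d\rho\,dY .
\]
By \eqref{vac}, $\Ric(h)=w\,d\rho^2/(2\rho)+O(1)$. So \eqref{conf}, applied to $(\rho,\hat h)$, shows that $\hat\nabla d\rho-\frac12w\,d\rho^2$ is a multiple of $\hat h$ at $\rho=0$. Its $zz$-component is zero, so it vanishes. Thus $\Theta_1=\Xi_1=0$ and $\beta_1=-w/2$.

Changing the sign of $e_0$ if necessary, we may assume that the volume form is $\frac i2\beta X\,dX\wedge dY\wedge dz$. By \eqref{vac}, $dA=*\big(2d\Phi_J+4(\Phi_Jd\Phi_M-\Phi_Md\Phi_J)+\dots\big)$, where the omitted terms are at least cubic in $\Phi$. Therefore
\[
(dA)_{Xz}=i\psi X^{-1/2}+O(X^{-3/2}),\qquad(dA)_{XY}=i\psi_zX^{-3/2}+O(X^{-2}).
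\]
Neither expression contains $X^{-1}$, and we integrate them in $X$. The $X^0$-term of $A_z$ is obtained by integrating in $Y$ the $X^0$-term of $(dA)_{Yz}$, which is $4i(\psi u_Y-u\psi_Y)=O(Y^{-3})$.
\end{proof}

A change of gauge does not affect $K$ as a polynomial in $E$ and $p-EA$, so we use this gauge from now on.

\subsection{The equation for an integral}
Write $P=p_Y$, $J=p_z$, and regard $E$ and $\mu=-2H$ as parameters. Put
\[
k^2=E^2-\mu,\qquad\nu=2E^2-\mu,\qquad\varepsilon=5E^2-\mu .
\]
The relation $2H=-\mu$ reads
\begin{multline}\label{shell}
\frac4\beta\,p_X\big(P-EA_Y+\Xi(J-EA_z)\big)-\frac{4\Theta}{\beta^2}p_X^2+\frac{(J-EA_z)^2}{X^2}=e^{-4U}E^2-e^{-2U}\mu\\
=k^2-2\nu uX^{-1/2}+\big(4E^2(u^2+w)-2\mu w\big)X^{-1}+O(X^{-3/2}).
\end{multline}
We solve it as $p_X=-\hh$, where $\hh$ is a series in $P^{-1}$, and substitute the result into $K$. The series so obtained is again denoted by $K$. It satisfies
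\begin{equation}\label{eqK}
K_X+\{K,\hh\}=0,\qquad\{f,f'\}=f_Yf'_P-f_Pf'_Y+f_zf'_J-f_Jf'_z .
\end{equation}
The quadric \eqref{shell} is irreducible. So for given $(E,\mu)$ the series is zero only if the integral vanishes on the corresponding level set.

We use the following gradings, in which $Y$ and $z$ have weight zero:
\begin{align*}
(\mathrm A)\quad&\wt X=2,\quad\wt P=1,\quad\wt J=1;\\
(\mathrm B_\eta)\quad&\wt X=2,\quad\wt P=\eta,\quad\wt J=\eta+1\qquad(\eta=1,2,\dots).
\end{align*}
When \eqref{shell} is solved by iteration, each step multiplies by $A_Y/P$, $\Xi(J-EA_z)/P$ or $\Theta p_X/P$. These have negative weight in every one of the gradings. Hence the weights of $\hh$ and $K$ are bounded above, and each homogeneous component is \emph{finite}, that is, it contains finitely many monomials in $X^{1/2},P,J$. This is where we use that $K$ is polynomial in momenta. We denote by $K_0$, $\hh_0$ the leading components, and by $K_i$, $\hh_i$ the components whose weight is smaller by $i$.

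In the grading (A), equation \eqref{shell} gives
\begin{equation}\label{hA}
\begin{gathered}
-4P\hh_0=k^2,\qquad-4P\hh_1=-2\nu uX^{-1/2},\\
-4P\hh_2=\frac{3\varepsilon w}{2X}-\frac{J^2}{X^2}+\frac{k^4\Theta|_{X=\infty}}{4P^2}+2iE\Big(\frac{2J\psi}{X^{3/2}}-\frac{k^2\psi_z}{PX^{1/2}}\Big).
\end{gathered}
\end{equation}
Indeed, the coefficient of $X^{-1}$ is $4E^2(u^2+w)-2\mu w+4E^2\psi^2-\frac12k^2w=\frac32\varepsilon w$.

In the grading $(\mathrm B_\eta)$ with $\eta>1$, the leading even and odd components of $\hh$ are
\begin{equation}\label{hB}
\hh_0=\frac{J^2}{4X^2P}\qquad\text{and}\qquad-\frac{iEJ\psi}{X^{3/2}P}.
\end{equation}
In all the gradings $(\mathrm B_\eta)$, the $(z,J)$-part of the bracket has weight one less than its $(Y,P)$-part.

Thus the leading part of \eqref{eqK} is $(\partial_X+\tau_X\partial_Y)K_0=0$, where
\[
\tau=\frac{k^2X}{4P^2}\ \text{ for (A)},\qquad\tau=\frac{J^2}{4XP^2}\ \text{ for }(\mathrm B_\eta),\ \eta>1 .
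\]
Comparing powers of $X$, we obtain:
\begin{itemize}
\item[(F)] A finite solution of this equation equals $f(Y-\tau,z,P,J)$, where $f$ is its $X^0$-coefficient, and $f$ is a polynomial in $Y$. In particular, the solution is even.
\end{itemize}
We shall pass to the variable $Y_0=Y-\tau$, expanding in powers of $\tau$. This preserves the bracket in $(Y,P)$ and turns the leading operator into $\partial_X$. The word ``finite'' always refers to the original variable $Y$.

Every $v\in Y^{-1/2}\cc[[Y^{-1}]]$ equals $\lambda_v\big((Y-\zeta)^{-1/2}\big)$ for a unique linear functional $\lambda_v$ on $\cc[\zeta]$, applied termwise to the expansion in $Y^{-1}$. Put
\[
\hat v=\lambda_v\big((Y-\zeta)^{-1}\big),\qquad I[v]=\int_0^\tau s^{-1/2}v(Y_0+s)\,ds .
\]
The map $v\mapsto\hat v$ commutes with $\partial_Y$ and with differentiation in a parameter. The series $\hat v$ is rational if and only if $v$ is a finite linear combination of functions $(Y-\zeta)^{-j-1/2}$ with integers $j\ge0$.

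\begin{lem}\label{abel}
Let $q_j$ be polynomials. If $\sum_jq_j(Y_0)\,I[\partial_Yv_j]$ is finite, then $\sum_jq_j\hat v_j$ is a polynomial in $Y$.
\end{lem}

\begin{proof}
Direct integration gives $I[v_Y]=-\tau^{1/2}\lambda_v\big((Y-\zeta)^{-1/2}(Y_0-\zeta)^{-1}\big)$. Since $(q_j(Y_0)-q_j(\zeta))/(Y_0-\zeta)$ is a polynomial, our sum equals, up to finite terms,
\[
-\sum_{n\ge0}\tau^{n+1/2}\lambda\big((Y-\zeta)^{-n-3/2}\big),\qquad\text{where }\lambda(\varphi)=\sum_j\lambda_{v_j}(q_j\varphi).
\]
If one of these coefficients vanishes, then $\lambda=0$. In that case
\[
\sum_jq_j\hat v_j=\sum_j\lambda_{v_j}\Big(\frac{q_j(Y)-q_j(\zeta)}{Y-\zeta}\Big)
\]
is a polynomial.
\end{proof}

\subsection{The symbol of an integral}
Let $K\ne0$. By (F), its leading component in the grading (A) is $f(Y_0,z,P,J)$, where
\[
f=\sum_{i=0}^df_i(Y,z)\,J^iP^{N-i},\qquad f_d\ne0,
\]
and the $f_i$ are polynomials in $Y,z,E,\mu$. We call $f$ the \emph{symbol} and $N$ the \emph{weight} of $K$. Symbols are multiplicative. We give $(E,\mu)$ generic values, so that in particular $E,k,\nu,\varepsilon\ne0$.

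Define $G=-M\log Y+O(Y^{-1})$ and $\tilde G=O(Y^{-1})$ by $G_Y=\hat u$, $\tilde G_Y=\hat\psi$, and put
\[
\mathfrak m=(P\tilde G_z-J\tilde G_Y)/P^2 .
\]

\begin{prop}[Principal equations]\label{principal}
The symbol has the following properties.
\begin{enumerate}
\item[(P1)] $\{f,w/P\}=0$.
\item[(P2)] $\{f,G\}$ is polynomial in $Y$.
\item[(P3)] $\{f,\mathfrak m\}+\{f^1,G\}$ is polynomial in $Y$, for some $f^1$ which is polynomial in $Y$.
\item[(P4)] $(N-d)f_d\hat\psi$ is polynomial in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
In the grading (A) and the variable $Y_0$, the next two components of \eqref{eqK} are
\[
\partial_XK_1+\{f,\hh_1\}=0,\qquad\partial_XK_2+\{K_1,\hh_1\}+\{f,\hh_2\}=0 .
\]
By (F), $K_1^{\ev}$ is polynomial in $Y_0$. The odd parts can be integrated termwise and uniquely:
\[
K_1^{\od}=-\{f,\chi_1\},\qquad K_2^{\od}=-\{K_1^{\ev},\chi_1\}-\{f,\chi_2\},
\]
where, by \eqref{hA} and one integration by parts,
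\begin{align*}
\chi_1&=\int\hh_1\,dX=\frac\nu k\,I[u],\\
\chi_2&=\int\hh_2^{\od}dX=\frac{2iEJ\psi}{X^{1/2}P}+\frac{iEk}{P^2}\big(P\,I[\psi_z]-J\,I[\psi_Y]\big).
\end{align*}

Both $K_1^{\od}$ and $K_2^{\od}$ are finite. The first term of $\chi_2$ contributes only finite terms, and so does $\partial_P$ acting on the upper limit of $I$. All other terms are polynomials in $Y_0$ times expressions $I[v]$, where $v$ is a derivative of $u$ or $\psi$. By \eqref{decay} such a $v$ has no term $Y^{-1/2}$, so it is the $Y$-derivative of a series in $Y^{-1/2}\cc[[Y^{-1}]]$. Apply Lemma \ref{abel} to the coefficient of each power of $J$. Its effect is to replace $I[u]$ by $G$ and $I[\psi]$ by $\tilde G$. This gives (P2) and (P3).

Now take the coefficient of $X^{-1}$ in the second equation. A derivative $\partial_XK_2$ has no such term. Neither has $\{K_1^{\od},\hh_1\}$, since its factors contain only powers $X^{\ge1/2}$ and $X^{\ge-1/2}$. The coefficient of $X^{-1}$ in $\hh_2$ is $-3\varepsilon w(Y_0)/(8P)$. This gives (P1).

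For (P4) we use the grading $(\mathrm B_\eta)$. The $X^0$-coefficient of $K$ consists of terms $J^iP^j$ with $i+j\le N$, and those with $i+j=N$ form $f$. Moreover, $3i+2j$ is bounded above, being the weight in $(\mathrm B_2)$. Hence for large $\eta$ the leading term of this coefficient is $f_dJ^dP^{N-d}$. By (F), $K_0=f_d(Y_0)J^dP^{N-d}$.

Consider the odd part of \eqref{eqK}. By (F), the leading operator annihilates no non-zero finite odd expression. So the highest odd component of $K$ is determined by $K_0$ and \eqref{hB}. It equals $-\{K_0,\chi\}$, with the bracket taken in $(Y_0,P)$ and
\[
\chi=-\int\frac{iEJ\psi}{X^{3/2}P}\,dX=2iE\,I[\psi].
\]
Up to finite terms this is $2iE(N-d)f_d(Y_0)J^dP^{N-d-1}I[\psi_Y]$, and Lemma \ref{abel} gives (P4).
\end{proof}

Taking the coefficient of $J^i$ in (P1) and (P2), we get
\begin{gather}
w\,\partial_Yf_i+(N-i)f_iw_Y+(i+1)f_{i+1}w_z=0,\label{c1}\\
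(N-i)f_iG_Y+(i+1)f_{i+1}G_z\ \text{ is polynomial in }Y.\label{c2}
\end{gather}
For $i=d$, equation \eqref{c1} says that $f_d=c(z)\,w^{-(N-d)}$. Since $f_d$ is a polynomial in $Y$ and $w\sim M^2/Y$, we always have
\begin{equation}\label{dN}
0\le d\le N .
\end{equation}

\section{Special solutions}\label{S4}

We call $F$ \emph{special} if, for some integer $q\ge0$ and some $\mathbf a\in\rr^3$,
\begin{equation}\label{special}
F=-M\frac{(Y+\zeta)^q}{(Y-\zeta)^{q+1/2}},\qquad\bar F=-M\frac{(Y-\zeta)^q}{(Y+\zeta)^{q+1/2}},\qquad\zeta=2i\,\mathbf a\cdot\ell(z).
\end{equation}
By (M1) and (M2), the metric is then axisymmetric, and it is Kerr if $q=0$ or $\mathbf a=0$.

\begin{prop}\label{spec}
Suppose that for uncountably many $z$ the series $\hat u$ and $\hat\psi$ are rational in $Y$, and $w^{-j}$ is a polynomial in $Y$ for some $j\ge1$. Then $F$ is special.
\end{prop}

\begin{proof}
Fix such a $z$. We have finite sums $F=\sum_\zeta F_\zeta$ and $\bar F=\sum_\zeta\bar F_\zeta$, where $F_\zeta$ and $\bar F_\zeta$ are products of $(Y-\zeta)^{-1/2}$ and polynomials in $(Y-\zeta)^{-1}$.

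The functions $1$ and $\sqrt{(Y-\zeta)(Y-\zeta')}$, for distinct unordered pairs $\zeta\ne\zeta'$, are linearly independent over $\cc(Y)$. Call their rational multiples \emph{classes}. A power of $w$ is rational, so changing the signs of the square roots multiplies $w$ by constants. Hence $w$ lies in one class. Since $w^{-j}$ is a polynomial of degree $j$, there are two cases.

\smallskip\noindent\emph{Case $w=M^2/(Y-\zeta_1)$.}
Then $\sum_\zeta F_\zeta\bar F_\zeta=w$. A non-zero summand has a pole at $\zeta$ and nowhere else. So $F_{\zeta_1}=\bar F_{\zeta_1}=-M(Y-\zeta_1)^{-1/2}$, and $F_\zeta\bar F_\zeta=0$ for $\zeta\ne\zeta_1$. The class of the pair $\zeta,\zeta_1$ gives $F_\zeta+\bar F_\zeta=0$. Hence $F_\zeta=\bar F_\zeta=0$ for $\zeta\ne\zeta_1$.

\smallskip\noindent\emph{Case $w=M^2/\sqrt{(Y-\zeta_1)(Y-\zeta_2)}$ with $\zeta_1\ne\zeta_2$.}
Now $F_\zeta\bar F_\zeta=0$ for all $\zeta$. So the non-zero products $F_\zeta\bar F_{\zeta'}$ lie in distinct classes, and there is only one of them. We may assume $F=R\,(Y-\zeta_1)^{-1/2}$ and $\bar F=\bar R\,(Y-\zeta_2)^{-1/2}$. Here $R\bar R=M^2$, the function $R$ has a pole at most at $\zeta_1$, and $\bar R$ at most at $\zeta_2$. Therefore $R=-M\big((Y-\zeta_2)/(Y-\zeta_1)\big)^q$ with $q\ge0$.

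\smallskip
In both cases \eqref{decay} shows that \eqref{special} holds at the given $z$, with some number $\zeta$. The coefficient of $Y^{-3/2}$ in $F$ is then $-M(2q+\frac12)\zeta$. On the other hand, it equals $P_1(\ell(z))$, and $P_1$ is purely imaginary. One value of $q$ occurs for infinitely many $z$. Since the coefficients of $F$ and $\bar F$ are polynomial in $z$, \eqref{special} holds identically.
\end{proof}

\begin{corol}\label{dlessN}
If some integral has a symbol with $d<N$, then $F$ is special.
\end{corol}

\begin{proof}
We have seen that $w^{-(N-d)}$ is a polynomial in $Y$. By \eqref{c2} for $i=d$ and by (P4), $\hat u$ and $\hat\psi$ are rational for generic $z$.
\end{proof}

\section{Existence of the axis. Proof of Theorem \ref{main1}}\label{S5}

It remains to study symbols with $d=N$. We identify $\mathfrak{so}(3,\cc)$ with the polynomials $a(z)$ of degree $\le2$. The corresponding angular momentum of the flat metric $dX\,dY+X^2dz^2$ is
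\begin{equation}\label{La}
L_a=aJ+a'(YP-Xp_X)+a''\,\frac{YJ}{2X}.
\end{equation}
The rotation $a$ acts on the polynomials $P_l(\ell(z),\dots,\ell(z))$ by $a\partial_z-la'$.

\begin{prop}\label{axis}
Suppose $F$ is not special, and let $K\ne0$ be a polynomial integral. Then $d=N$. If $N=0$, the symbol is constant. If $N\ge1$, then $f_N=a(z)^N$, where $a$ is a polynomial of degree $\le2$, and the rotation $a$ preserves $u$ and $\psi$.
\end{prop}

\begin{proof}
By Corollary \ref{dlessN}, $d=N$, so $f_N=c(z)$ is a non-zero polynomial. We work near a generic value of $z$. Steps 1, 3 and 4 concern the case $N\ge1$.

\smallskip\noindent\emph{Step 1: the form of the symbol.}
Put $\gamma^*=f_{N-1}/(Nc)$. Equation \eqref{c1} for $i=N-1$ reads $(\gamma^*w)_Y+w_z=0$. Since $\gamma^*$ is a polynomial in $Y$, \eqref{decay} forces $\gamma^*=\gamma(z)Y$. The same equation says that $J+\gamma YP$ commutes with $w/P$. Expand $f$ in powers of $J+\gamma YP$ and apply (P1) to each coefficient. We obtain
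\begin{equation}\label{form}
f=\sum_{i=0}^Nc_i(z)\,(J+\gamma YP)^i(P/w)^{N-i},\qquad c_N=c,\quad c_{N-1}=0,
\end{equation}
where each $c_iw^{-(N-i)}$ is a polynomial in $Y$.

\smallskip\noindent\emph{Step 2: the part of highest degree depends only on $L$.}
Give $X,Y,J$ degree one and $z,P$ degree zero. This is the degree with respect to dilations of $x$. By \eqref{form}, and trivially for $N=0$, the symbol has degree $N$. Its part of that degree is $J^NQ(z,\delta)$, where $\delta=PY/J$ and
\[
Q(z,\delta)=\sum_ic_i(z)(1+\gamma\delta)^i(\delta/M^2)^{N-i}.
\]
By Lemmas \ref{finite} and \ref{bondi}, the part of $K$ of highest degree $N'\ge N$ is a polynomial $C(p,L)$, homogeneous of degree $N'$ in $L$. It is taken modulo $p\cdot p=k^2$ and $p\cdot L=0$. Choose a representative of the least possible degree $N''$ in $p$.

In the grading (A), the leading parts of $p$ and $L_a$ are $2P\ell(z)$ and $aJ+a'PY_0$. They parametrise a dense subset of the variety $p\cdot p=p\cdot L=0$, which is a reduced and irreducible complete intersection. So $C$ has weight exactly $N'+N''$. This weight is at most $N$, whence $N'=N$ and $N''=0$.

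Thus $J^NQ(z,\delta)$ is a polynomial in the three functions $J\big(a(z)+\delta a'(z)\big)$, $a=1,z,z^2$. For $N=0$ it is constant, as claimed. These three functions are invariant under $(z,\delta)\mapsto(z+2\delta,-\delta)$. Therefore
\begin{equation}\label{sym}
Q(z,\delta)=Q(z+2\delta,-\delta).
\end{equation}

From now on, let $a=c^{1/N}$. The terms of order $\delta$ in \eqref{sym} give $\gamma=a'/a$. Put $\hat J=aJ+a'YP$ and $\kappa_i=c_i/a^i$, so that
\[
f=\sum_i\kappa_i(z)\hat J^i(P/w)^{N-i},\qquad\kappa_N=1,\quad\kappa_{N-1}=0 .
\]
With $b_j=\kappa_{N-j}/(NM^{2j})$, and $b_j=0$ for $j>N$, we have
\[
Q^{1/N}=a+a'\delta+\frac{b_2}{a}\,\delta^2+\frac{b_3-a'b_2}{a^2}\,\delta^3+O(\delta^4).
\]
The terms of order $\delta^3$ in \eqref{sym} now give
\begin{equation}\label{third}
a^2a'''=3(ab_2'-b_3).
\end{equation}

\smallskip\noindent\emph{Step 3: the moments are powers of $a$.}
By \eqref{c2} for $i=N-1$, the series $G_z+\gamma YG_Y$ is a polynomial in $Y$. It has no positive powers of $Y$, so it equals $-M\gamma$. Hence the coefficient of $Y^{-l-1/2}$ in $u$ is a constant multiple of $a^l$. By $(\gamma Yw)_Y+w_z=0$, the same holds for the coefficient of $Y^{-l-1}$ in $w$. Since $\psi^2=w-u^2$, it holds for $\psi$ as well. In other words, $Y^{1/2}u$, $Y^{1/2}\psi$, $Yw$ and $\tilde G$ are functions of $Y/a$ alone. It only remains to prove that $a'''=0$.

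\smallskip\noindent\emph{Step 4: the $\kappa_i$ are constant.}
Suppose that some $\kappa_i$ is not constant. Then $i<N$, and $w^{-(N-i)}$ is a polynomial in $Y$. The bracket $\{\hat J,G\}=Ma'$ does not depend on $Y$. So the coefficient of $\hat J^i$ in (P2) shows that $\hat u=G_Y$ is rational in $Y$. Then $G_z$ is rational too, and by (P3) so is $\{f,\mathfrak m\}$.

Use the canonical coordinates $(Y/a,\ aP,\ \int dz/a,\ \hat J)$. By Step 3,
\[
\mathfrak m=-\hat Jm,\qquad\text{where}\quad m=\hat\psi/(aP^2),
\]
and both $m$ and $n=P/w$ depend only on $Y/a$ and $aP$. Put $B=\{n,m\}/n$. The coefficient of $\hat J^j$ in $-\{f,\mathfrak m\}$ is
\[
(N-j+1)\,\kappa_{j-1}n^{N-j+1}B+a\kappa_j'\,n^{N-j}m ,
\]
and it is rational in $Y$. Recall that $n^{N-j}$ is a polynomial in $Y$ whenever $\kappa_j\not\equiv0$.

First let $j-1$ be the largest index below $N$ with $\kappa_{j-1}\not\equiv0$. Then $\kappa_j'=0$, so $B$ is rational. Next let $j=i$. It follows that $m$, and hence $\hat\psi$, is rational. By Proposition \ref{spec}, $F$ is special, contrary to our assumption.

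So all $\kappa_i$ are constant, and $a^2a'''$ is constant by \eqref{third}. If $c$ is constant, then $a'''=0$. Otherwise let $z_0$ be a root of $c$, so that $a\sim\mathrm{const}\cdot(z-z_0)^e$ with $e>0$. For $e\ne1,2$ we would have $a^2a'''\sim\mathrm{const}\cdot(z-z_0)^{3e-3}$, which is not constant. For $e=1,2$ the function $a^2a'''$ vanishes at $z_0$. Hence $a'''=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $F$ is special, the metric is axisymmetric. Suppose it is not special, and let $K\notin\rr[H,E]$ be a polynomial integral.

If $N=0$, then by Proposition \ref{axis} the symbol is a polynomial in $E$ and $\mu$. Subtracting it from $K$ gives a non-zero integral of negative weight, which contradicts \eqref{dN}. So $N\ge1$, and a non-zero $a\in\mathfrak{so}(3,\cc)$ preserves the moments of $\Phi_M$ and $\Phi_J$. These moments are real, so the real and imaginary parts of $a$ preserve them too. By (M1), $g$ is axisymmetric.
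\end{proof}

\section{The algebra of integrals. Proof of Theorem \ref{main2}}\label{S6}

By Theorem \ref{main1} we may assume that $g$ is axisymmetric and not Kerr. The rotations preserving the moments then form a one-dimensional algebra, since otherwise $F=-MY^{-1/2}$. Take $e_0$ along the axis. The complexified rotations act by $(X,Y,z)\mapsto(X/\lambda,\lambda Y,\lambda z)$, and all constructions of Lemma \ref{bondi} commute with them. So, up to a constant factor,
\[
\mathcal J=zJ+YP-Xp_X ,
\]
and the symbol of $\mathcal J$ is $zJ+YP$.

\subsection{The non-special case}
Let $K\ne0$ be an integral. By Proposition \ref{axis}, $f_N=\varphi(E,\mu)z^N$ with a polynomial $\varphi$. The integral $K-\varphi\,\mathcal J^N$ cannot have weight $N$, because its symbol would then have $d<N$. By induction on $N$ and \eqref{dN}, $K$ is a polynomial in $H,E,\mathcal J$.

\subsection{The special case: invariant integrals}
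Now let $F$ be given by \eqref{special}, with $q\ge1$ and $\mathbf a\ne0$.

\begin{lem}\label{Blem}
For $\zeta\ne0$, the function $\mathcal B=uu_{YY}-3u_Y^2$ is non-zero, and $\mathcal B^j$ is not rational in $Y$ for any integer $j\ne0$.
\end{lem}

\begin{proof}
We have $2u=F+\bar F$. Hence $4\mathcal B=R_1+R_2$, where
\[
R_1=FF_{YY}-3F_Y^2+\bar F\bar F_{YY}-3\bar F_Y^2,\qquad R_2=F\bar F_{YY}+F_{YY}\bar F-6F_Y\bar F_Y .
\]
The function $R_1$ is rational, and $R_2$ is a rational multiple of $\sqrt{Y^2-\zeta^2}$. At $Y=\zeta$ the functions $F$ and $\bar F$ have orders $-e$ and $q$, where $e=q+\frac12$. So the leading coefficients of $R_1$ and $R_2$ there are non-zero multiples of
\[
e(e+1)-3e^2=-2qe\qquad\text{and}\qquad q(q-1)+e(e+1)+6qe .
\]
Thus $R_1$ and $R_2$ are both non-zero. If a power of $\mathcal B$ were rational, then $(R_1-R_2)/(R_1+R_2)$ would be constant, which is impossible.
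\end{proof}

\begin{prop}\label{inv}
Every polynomial integral commuting with $\mathcal J$ is a polynomial in $H,E,\mathcal J$.
\end{prop}

\begin{proof}
Let $K$ be a homogeneous counterexample of least degree $D$. Put $E=\mu=1$, so that $k=0$, $\nu=1$ and $\varepsilon=4$, and use the grading $(\mathrm B_1)$. By \eqref{shell},
\[
\hh_0=\frac{J^2}{4X^2P},\qquad\hh_1=\frac{u}{2X^{1/2}P}-\frac{iJ\psi}{X^{3/2}P},\qquad\hh_2^{\ev}=-\frac{3w}{2XP}+O(X^{-2}).
\]
Statement (F) applies with $\tau=J^2/(4XP^2)$. In the variable $Y_0$ we have $\hh_1=h_1X^{-1/2}+h_3X^{-3/2}+O(X^{-5/2})$, where
\[
h_1=\frac{u}{2P},\qquad h_3=\frac{J^2u_Y}{8P^3}-\frac{iJ\psi}{P}.
\]
In the rest of this proof, brackets are taken in $(Y_0,P)$ only. If $K\ne0$ on our level, then \eqref{eqK} gives
\begin{gather*}
K_1^{\od}=-\{K_0,\ 2h_1X^{1/2}-2h_3X^{-1/2}+\dots\},\qquad\partial_XK_1^{\ev}=-\partial_zK_0\,\partial_J\hh_0,\\
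\partial_XK_2^{\ev}+\{K_1^{\od},\hh_1\}+\{K_0,\hh_2^{\ev}\}+\partial_zK_1^{\ev}\,\partial_J\hh_0=0 .
\end{gather*}
We have $K_1^{\ev}=O(1)$, so the last term of the third equation is $O(X^{-2})$. Taking the coefficient of $X^{-1}$ in that equation and using the Jacobi identity, we obtain $\{K_0,W\}=0$, where
\[
W=-\frac{3w}{2P}-2\{h_1,h_3\}=-\frac{3w}{2P}-\frac{iJ(u_Y\psi-u\psi_Y)}{P^3}-\frac{J^2\mathcal B}{8P^5}.
\]

Let $\varphi(Y_0,z)J^iP^j$ be the term of $K_0$ with the lowest power of $P$. Then $5\mathcal B\varphi_Y+j\mathcal B_Y\varphi=0$, so $\varphi^5\mathcal B^j$ does not depend on $Y$. Since $\varphi$ is a polynomial, Lemma \ref{Blem} gives $j=0$ and $\varphi=\varphi(z)$. The difference $K_0-\varphi J^i$ also commutes with $W$, and it contains only positive powers of $P$. By the same argument it is zero.

Since $K$ is invariant under rotations, $K_0=\mathrm{const}\cdot(zJ)^i$. This is also the leading component of $\mathrm{const}\cdot\mathcal J^i$, which we subtract from $K$. The weight decreases, and the argument above shows that it cannot become negative. After finitely many steps we find that $K=\sum_ic_i\mathcal J^i$ on the level $E=\mu=1$, with constants $c_i$. Comparing degrees in the momenta gives $i\le D$.

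By homogeneity, $K-\sum_ic_iE^{D-i}\mathcal J^i$ vanishes on the quadric $E^2+2H=0$. So it is divisible by $E^2+2H$, and the quotient is an invariant integral of degree $D-2$. This contradicts the choice of $K$.
\end{proof}

\subsection{The special case: eigenvectors of $\{\mathcal J,\cdot\}$}\label{modes}
The operator $\{\mathcal J,\cdot\}$ generates a circle action on the space of complex integrals of a given degree, so it is diagonalisable. Let $K$ be an eigenvector. Its complex conjugate $\bar K$ has the opposite eigenvalue, so $K\bar K$ is a polynomial in $H,E,\mathcal J$ by Proposition \ref{inv}.

Hence, for generic $(E,\mu)$, the product of the symbols of $K$ and $\bar K$ is a constant multiple of a power of $zJ+YP$. This polynomial is irreducible, so both symbols have the form $\mathrm{const}\cdot(zJ+YP)^iP^j$. By \eqref{dN} both exponents $j$ are non-negative. Their sum is zero, so both vanish. Thus the symbol of $K$ is invariant under rotations, and the eigenvalue is zero.

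\subsection{Summing up}
If $g$ is not axisymmetric, Theorem \ref{main1} gives (i). If $g$ is axisymmetric and $F$ is not special, we proved (ii) in \S6.1. If $F$ is special with $q\ge1$ and $\mathbf a\ne0$, then all integrals commute with $\mathcal J$ by \S\ref{modes}, and Proposition \ref{inv} gives (ii). In the remaining cases $g$ is Kerr by (M1) and (M2). Theorem \ref{main2} is proved.

\section{Conclusion}

For stationary, asymptotically flat vacuum metrics of non-zero mass, we showed that any additional polynomial integral forces axial symmetry, and that only Kerr metrics have integrals beyond $H$, $E$ and $\mathcal J$. The proof leaves the following questions open.

\begin{prob}
Treat the case of zero mass.
\end{prob}

We used $M\ne0$ to exclude Jordan blocks in Proposition \ref{stat}, and again through the asymptotics $w\sim M^2/Y$.

\begin{prob}
Does Theorem \ref{main1} hold for integrals which are rational in momenta?
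\end{prob}

The finiteness of the homogeneous components, on which (P2)--(P4) rest, fails for such integrals.

\begin{prob}
Extend Theorem \ref{main1} to the Einstein--Maxwell equations.
\end{prob}

There the null cone carries a second generating function, and $w$ should be replaced by a quadratic expression in both.

\end{document}
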